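# The universal property of weak omega-categories

Claude

*Autonomous unpublished manuscript*

## Abstract

The Gray tensor product of strict omega-categories comes from the tensor product of chain complexes, and the tensor product of weak omega-categories, or $(\infty,\infty)$-categories, has been derived from the strict one. We show that weak omega-categories and their tensor product are determined by one-dimensional category theory. They form the presentably monoidal $\infty$-category freely generated by a lax monoidal functor, preserving colimits and the unit, from $\infty$-categories under the cartesian product. Equivalently, the Al-Agl–Brown–Steiner equivalence between globular omega-categories and cubical omega-categories with connections has a counterpart for weak omega-categories. The coherence problem for the connections reduces to the contractibility of the iterated sources and targets of oriented simplexes. As applications we recognise the tensor product from two conditions and classify its actions.

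## 1. Introduction

The subject of this paper is the theory of weak $\omega$-categories. In the strict theory, Steiner [22] used chain complexes to describe the morphisms between globes, simplexes and cubes, and to construct the biclosed monoidal structure now called the Gray tensor product; see also Ara–Maltsiniotis [3]. The strict theory also has a description by generators and relations: by a theorem of Al-Agl, Brown and Steiner [2], a strict $\omega$-category is a cubical set with compositions and connections. Campion [7] extended Steiner's tensor product to weak $\omega$-categories. His characterisation takes all the strict morphisms between cubes as given, so it presupposes the strict theory in every dimension. We ask what generates the weak theory.

The answer is that $\infty$-categories and their cartesian product generate it. For $\infty$-categories $P$ and $Q$ there is a comparison $P\otimes Q\to P\times Q$, and these comparisons make the inclusion of $\infty$-categories into weak $\omega$-categories a lax monoidal functor preserving colimits and the unit. Our main result, Theorem 6.5, says that this is the *universal* such functor. Its statement singles out the weak $\omega$-categories, with their tensor product, without mentioning higher cells, pasting diagrams or strict higher categories. In concrete terms, a weak $\omega$-category amounts to a system of spaces $X(P_1,\dots,P_k)$ which form an $\infty$-category in each variable, are unchanged when a one-point variable is omitted, and carry coherently associative and unital maps
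$$X(\dots,P\times Q,\dots)\to X(\dots,P,Q,\dots).$$
These maps play the part of the connections in [2].

The proof depends on Campion's results and on a two-dimensional theorem of Loubaton [18]. The difficulty which has no strict counterpart is that the connections come with infinitely many coherence homotopies. We show that a morphism of the underlying multiple categories respects all of them in an essentially unique way. The obstructions are controlled by certain simplicial complexes, which turn out to be the supports of the terms in Steiner's atoms for simplexes, and these complexes are contractible.

Section 2 states the quoted results. Section 3 constructs the universal object, whose members we call cubical categories. Section 4 contains the combinatorics, and Section 5 applies it to connections. The equivalence is proved in Section 6 and compared with earlier work in Section 7. Applications follow in Section 8.

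## 2. Globular categories and double categories

We begin by fixing notation and recording what we need from the literature.

An $\infty$-category is an $(\infty,1)$-category, and $\mathbf{Cat}$ is the $\infty$-category of small $\infty$-categories. Presheaves take values in spaces, and all limits and colimits are meant in the homotopical sense. A monoidal $\infty$-category is *presentably monoidal* if it is presentable and its tensor product preserves colimits in each variable. No symmetry is assumed.

Write $[m]$ for the ordered set $\{0<\dots<m\}$ and $1$ for $[0]$. Let $\mathbf P$ be the full subcategory of $\mathbf{Cat}$ on the finite products of the $[m]$. Since $\mathbf P$ contains $\Delta$, the restricted Yoneda embedding makes $\mathbf{Cat}$ an accessible localisation of $\mathrm{Psh}(\mathbf P)$. We call the presheaves in its image *categorical*.

**Definition 2.1.** A *$k$-fold category* is a presheaf $Z$ on $\mathbf P^k$ which is categorical in each variable. It is *globular* if, for each $i$, the restriction of $Z$ to $P_i=1$ is independent of $P_{i+1},\dots,P_k$. We write $\mathbf M_k$ for the $\infty$-category of $k$-fold categories and $\mathbf W_k$ for the full subcategory of globular ones. Setting the last variable equal to $1$ gives two towers, and we put
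$$\mathbf M=\lim_k\mathbf M_k,\qquad \mathbf W=\lim_k\mathbf W_k.$$
The objects of $\mathbf W$ are the *weak $\omega$-categories*.

By restriction to $\Delta^k$, a $k$-fold category is the same as a multisimplicial space which is a complete Segal space in each variable. The globular ones are Barwick's $k$-fold complete Segal spaces, because his completeness condition implies completeness in every variable [16, Lemma 2.8]. Thus $\mathbf W_k$ is the standard $\infty$-category of $(\infty,k)$-categories [4], and $\mathbf W$ is that of $(\infty,\infty)$-categories, formed as a limit along cores [21].

We use the following standard facts. The subcategory $\mathbf{Cat}=\mathbf W_1$ of $\mathbf W$ is reflective and coreflective. The strict $\omega$-categories whose only invertible cells are identities form a full subcategory of $\mathbf W$, with discrete mapping spaces. This subcategory contains the globes $D_k$, which corepresent the spaces of $k$-cells $Z([1],\dots,[1])$. It also contains Joyal's category $\Theta$, which is dense in $\mathbf W$, and the expression of an object of $\Theta$ as a globular sum is a colimit in $\mathbf W$.

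A *strong Steiner complex* is an augmented directed complex with a finite strongly loop-free unital basis. We follow [22] in writing $\nu K$ for the associated $\omega$-category, $\langle b\rangle$ for the atom of a basis element $b$, and $G[k]$ for the complex with $\nu G[k]=D_k$.

**Theorem 2.2** (Campion [6], [7]). *There is a presentably monoidal structure $\otimes$ on $\mathbf W$, with unit $1$, and the following statements hold.*

(i) *The functor $\nu$ from strong Steiner complexes to $\mathbf W$ is monoidal.*

(ii) *The reflection $(\mathbf W,\otimes)\to(\mathbf{Cat},\times)$ is monoidal.*

(iii) *If a strong Steiner complex $K$ is obtained from a subcomplex $K'$ by adding one basis element $b$, then $\nu K$ is the pushout in $\mathbf W$ obtained from $\nu K'$ by attaching the cell $\langle b\rangle$ along its boundary.*

For an extension of (iii), see [8]. We need (iii) only for subcomplexes of globes and of cylinders on globes.

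**Definition 2.3.** A *directed interval* in a presentably monoidal $\infty$-category $\mathcal C$ is a colimit-preserving lax monoidal functor $\varphi\colon(\mathbf{Cat},\times)\to\mathcal C$ whose unit map $1_{\mathcal C}\to\varphi(1)$ is an equivalence.

The underlying functor of $\varphi$ amounts to a complete cocategory structure on the object $\varphi[1]$, which explains the name. The inclusion $\mathbf{Cat}\to\mathbf W$ is a directed interval. It is lax monoidal by Theorem 2.2(ii), and it preserves colimits because it has a right adjoint.

For $A\in\mathbf W$, let $SA$ be the pushout of
$$A\otimes[1]\longleftarrow A\sqcup A\longrightarrow 1\sqcup1 .$$
The next result is well known, and we include its proof by chain complexes.

**Proposition 2.4.** *There are equivalences $SD_k\simeq D_{k+1}$ compatible with the source and target inclusions.*

*Proof.* Let $v^-,v^+,e$ be the basis of $G[1]$. The basis of $G[k+1]$ consists of two vertices $v^-,v^+$ and an element $b'$ of dimension $|b|+1$ for each basis element $b$ of $G[k]$. Define a morphism $q\colon G[k]\otimes G[1]\to G[k+1]$ by
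$$q(b\otimes e)=b',\qquad q(b\otimes v^\alpha)=\begin{cases}v^\alpha&\text{if }|b|=0,\\0&\text{if }|b|>0.\end{cases}$$
The formula for atoms in a tensor product [22, Example 3.10] shows that $\nu q$ takes $\langle b\otimes e\rangle$ to $\langle b'\rangle$.

By Theorem 2.2, $D_k\otimes[1]$ is built from $D_k\sqcup D_k$ by attaching the cells $\langle b\otimes e\rangle$ in order of dimension. In the same way, $D_{k+1}$ is built from $1\sqcup1$ by attaching their images $\langle b'\rangle$. Hence $\nu q$ exhibits $D_{k+1}$ as $SD_k$. The morphisms $q$ commute with the source and target inclusions. ∎

We turn to *double categories*, by which we mean objects $D$ of $\mathbf M_2$. The first variable is called horizontal and the second vertical. The vertical $\infty$-category of $D$ is $VD=D(1,-)$. The horizontal $(\infty,2)$-category $HD\in\mathbf W_2$ is given by
$$HD([m],Q)=D([m],Q)\times_{D(1,Q)^{m+1}}D(1,1)^{m+1},$$
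and its underlying $\infty$-category is $D(-,1)$.

A *companion* of a vertical arrow is a horizontal arrow with the same ends, related to it by a unit square and a counit square satisfying the two triangle identities; see [19]. Morphisms of double categories preserve companions. We say that $D$ *has companions* if each vertical arrow has one.

Let $A\to B$ be an essentially surjective functor from an $\infty$-category to an $(\infty,2)$-category. It determines a Segal object $\mathrm{Sq}(A\to B)$ in $\mathbf{Cat}$, whose objects and vertical arrows come from $A$, whose horizontal arrows come from $B$, and whose squares are lax squares in $B$. The following is the two-dimensional case of the main theorem of [18]; see also [19].

**Theorem 2.5** (Loubaton). *The functor $(A\to B)\mapsto\mathrm{Sq}(A\to B)$ is fully faithful. Its image consists of the Segal objects in which every vertical arrow has a companion.*

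If $D=\mathrm{Sq}(A\to B)$ is also horizontally complete, then $A$ and $B$ are recovered as $VD$ and $HD$. A double category $D$ with companions therefore carries a natural functor
$$\kappa\colon VD\to HD,$$
and $D\mapsto\kappa$ is a fully faithful functor into the arrow category of $\mathbf W_2$.

We call $D$ *square* if it has companions and $\kappa$ induces an equivalence $D(1,-)\to D(-,1)$. The square double categories are those of the form $\mathrm{Sq}(B)$, where $A$ is taken to be the underlying $\infty$-category of $B$. The functor $B\mapsto\mathrm{Sq}(B)$ is fully faithful and preserves limits, so square double categories are closed under limits. For an $\infty$-category $C$ we have
$$\mathrm{Sq}(C)(P,Q)=\mathrm{Map}(P\times Q,C).$$
In particular, constant presheaves are square.

**Proposition 2.6.** *Let $C$ be an $\infty$-category and $D$ a double category.*

(i) *If $D$ has companions, then $V\colon\mathrm{Map}(\mathrm{Sq}(C),D)\to\mathrm{Map}(C,VD)$ is an equivalence.*

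(ii) *If there is a morphism $\mathrm{Sq}(C)\to D$ which is an equivalence whenever one of the variables is $1$, then $D$ is square.*

*Proof.* (i) A morphism of arrows from $\mathrm{id}_C$ to $\kappa$ is the same as a functor $C\to VD$.

(ii) Each vertical arrow of $D$ comes from $\mathrm{Sq}(C)$, so it has a companion. The condition on $\kappa$ follows from its naturality. ∎

## 3. Cubical categories

Our next task is to construct the universal directed interval.

Let $\Delta_+$ be the category of ordered sets $k=\{1<\dots<k\}$, for $k\ge0$, and order-preserving maps. A morphism $f\colon k\to l$ gives a functor $f_*\colon\mathbf P^k\to\mathbf P^l$ whose $j$th component is $\prod_{f(i)=j}P_i$. We write $f^*$ for restriction of presheaves along $f_*$.

**Definition 3.1.** The objects of the category $\mathbf E$ are the finite sequences $(P_1,\dots,P_k)$ in $\mathbf P$, with $k\ge0$. A morphism $(P_1,\dots,P_k)\to(Q_1,\dots,Q_l)$ consists of a morphism $f\colon k\to l$ in $\Delta_+$ and order-preserving maps $\prod_{f(i)=j}P_i\to Q_j$. Concatenation makes $\mathbf E$ monoidal.

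Thus $\mathbf E$ is the Grothendieck construction of $k\mapsto\mathbf P^k$. A presheaf $X$ on $\mathbf E$ consists of presheaves $X_k$ on $\mathbf P^k$ with coherent structure maps $f^*X_l\to X_k$.

**Definition 3.2.** A *cubical category* is a presheaf $X$ on $\mathbf E$ such that

(i) each $X_k$ is a $k$-fold category;

(ii) the structure map $f^*X_l\to X_k$ is an equivalence whenever $f$ is injective.

The full subcategory of cubical categories is denoted $\mathbf{Cub}$.

Condition (ii) says that entries equal to $1$ may be omitted. The structure maps for the surjections $k+1\to k$ are the *connections*
$$X(\dots,P\times Q,\dots)\to X(\dots,P,Q,\dots).$$
When $P$ or $Q$ is $1$, the connection is a section of one of the equivalences in (ii), so it is itself an equivalence. The two kinds of connection in [2] correspond to the maps $\min,\max\colon[1]\times[1]\to[1]$.

**Proposition 3.3.** *The $\infty$-category $\mathbf{Cub}$ is presentably monoidal and contains a universal directed interval. That is, for every presentably monoidal $\mathcal C$, restriction is an equivalence from colimit-preserving monoidal functors $\mathbf{Cub}\to\mathcal C$ to directed intervals in $\mathcal C$. The functor corresponding to $\varphi$ has a right adjoint, which sends $M$ to*
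$$(P_1,\dots,P_k)\mapsto\mathrm{Map}(\varphi P_1\otimes\dots\otimes\varphi P_k,M).$$

*Proof.* The category $\mathbf E$ is the monoidal envelope of $(\mathbf P,\times)$; see [20, §2.2.4]. Give presheaf categories the Day convolution. By [20, Proposition 4.8.1.10], the following are then equivalent:

- colimit-preserving monoidal functors $\mathrm{Psh}(\mathbf E)\to\mathcal C$;
- lax monoidal functors $\mathbf P\to\mathcal C$;
- colimit-preserving lax monoidal functors $\mathrm{Psh}(\mathbf P)\to\mathcal C$.

The localisation $\mathrm{Psh}(\mathbf P)\to\mathbf{Cat}$ is monoidal, because it extends a product-preserving functor into a cartesian closed $\infty$-category. Choose a set $\Sigma$ of morphisms whose local objects are the categorical presheaves. The colimit-preserving lax monoidal functors on $\mathbf{Cat}$ are then those on $\mathrm{Psh}(\mathbf P)$ which invert $\Sigma$.

Let $\Sigma'$ consist of the morphism $(\,)\to(1)$ and the left Kan extensions of the members of $\Sigma$ along the inclusion $\mathbf P\to\mathbf E$. Directed intervals correspond to the colimit-preserving monoidal functors on $\mathrm{Psh}(\mathbf E)$ which invert $\Sigma'$.

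A presheaf is a cubical category exactly when it is local for all morphisms $x\otimes s\otimes y$ with $s\in\Sigma'$ and with $x,y$ representable. Localisation at these morphisms is compatible with the tensor product, so it is monoidal [20, Proposition 2.2.1.9] and has the required universal property. The formula for the right adjoint follows from the Yoneda lemma. ∎

**Example 3.4.** Let $\mathbf W^{\mathrm{rev}}$ be $\mathbf W$ with the order of the tensor product reversed; this suits our ordering of the variables. Since the cartesian product is symmetric, the inclusion of $\mathbf{Cat}$ is a directed interval in $\mathbf W^{\mathrm{rev}}$. We obtain a monoidal functor $F\colon\mathbf{Cub}\to\mathbf W^{\mathrm{rev}}$, whose right adjoint is the *cubical nerve*
$$NC(P_1,\dots,P_k)=\mathrm{Map}(P_k\otimes\dots\otimes P_1,C).$$

We will prove that $N$ is an equivalence by passing through the following intermediate notion.

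**Definition 3.5.** A $k$-fold category is *square* if it is a square double category in each pair of adjacent variables, for all values of the other variables. These objects form a full subcategory $\mathbf Q_k$ of $\mathbf M_k$, and we put $\mathbf Q=\lim_k\mathbf Q_k$.

If $X$ is a cubical category, then Proposition 2.6(ii), applied to the connections, shows that each $X_k$ is square. Definition 3.2(ii) identifies $X_{k+1}(-,\dots,-,1)$ with $X_k$. Forgetting all the remaining structure gives a functor
$$R\colon\mathbf{Cub}\to\mathbf Q.$$

## 4. Words

Here we prove the combinatorial result which accounts for the coherence of connections.

**Definition 4.1.** A *word* is a non-empty finite sequence of letters $\mathsf a$ and $\mathsf c$ which begins and ends with $\mathsf c$. A morphism of words is an order-preserving map of positions which preserves the letters, the first position and the last position. The *rank* of a word is its number of maximal blocks of $\mathsf a$'s. We put $u_r=\mathsf c(\mathsf{ac})^r$.

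The rank of $w$ is the largest $r$ such that $u_r$ occurs as a subsequence of $w$. Hence the source of a morphism has rank at most that of its target. A word of rank $r$ has exactly one morphism to $u_r$, which collapses each block. A morphism to $u_r$ is surjective if and only if its source has rank $r$.

For sequences $v$ and $t$ in the two letters, let $K(v,t)$ be the following simplicial complex. Its simplexes are the non-empty sets $I$ of positions of $v$ such that $t$ occurs as a subsequence of $v\setminus I$.

**Lemma 4.2.** *If $v$ and $t$ are alternating sequences of lengths $n$ and $m$, with $0\le m<n$, then $K(v,t)$ is contractible.*

*Proof.* We use induction on $n$. Since $m<n$, the sequence $t$ occurs in $v$. Write $v=xv'$, where $x$ is a letter.

If $t$ is empty or does not begin with $x$, then no occurrence of $t$ uses the first position. In this case $K(v,t)$ is a cone with that position as apex.

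Otherwise $t=xt'$. The simplexes which avoid the first position form $K(v',t')$, and this is contractible by induction. If $m=n-1$, then $t$ and $v'$ have equal lengths and different first letters, so there are no other simplexes. If $m<n-1$, then the first position is a vertex with link $K(v',t)$, which is contractible by induction. Thus $K(v,t)$ is obtained from a contractible complex by attaching a cone on a contractible subcomplex. ∎

**Theorem 4.3.** *Let $T$ be a presheaf on the category of words which takes rank-preserving morphisms to equivalences. If $w$ has rank $r$, then the projection*
$$\lim_{\operatorname{rank}w'\le r}T(w')\longrightarrow T(w)$$
*is an equivalence.*

*Proof.* Let $y(w)$ be the presheaf represented by $w$. Let $U_r$ be the presheaf which is a point on words of rank at most $r$ and is empty elsewhere. Call a map of presheaves *good* if $\mathrm{Map}(-,T)$ takes it to an equivalence. Good maps are closed under composition, colimits and cobase change.

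We must show that $y(w)\to U_r$ is good, and we use induction on $r$. The map $y(w)\to y(u_r)$ is good by hypothesis, so we may take $w=u_r$. For $r=0$ we have $y(u_0)=U_0$.

For $r>0$, let $B\subset y(u_r)$ consist of the non-surjective morphisms. The square
$$\begin{array}{ccc}B&\longrightarrow&y(u_r)\\ \downarrow&&\downarrow\\ U_{r-1}&\longrightarrow&U_r\end{array}$$
is a pushout. Indeed, on words of rank less than $r$ the horizontal maps are bijections, and on the other words the vertical maps are bijections. It is therefore enough to show that $B\to U_{r-1}$ is good.

Write $u_r=\mathsf c\,v\,\mathsf c$, so that $v$ is alternating of length $2r-1$. The presheaf $B$ is the union, over the positions of $v$, of the subpresheaves of morphisms which miss that position. The intersection corresponding to a set $I$ of positions is $y(u_r\setminus I)$. Therefore
$$B\simeq\operatorname*{colim}_{I\ne\emptyset}\,y(u_r\setminus I).$$
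The rank $\rho(I)$ of $u_r\setminus I$ is less than $r$. By the inductive hypothesis, the map
$$B\longrightarrow\operatorname*{colim}_{I\ne\emptyset}\,U_{\rho(I)}$$
is good.

The value of the last colimit on a word of rank $s$ is the classifying space of the poset of non-empty $I$ with $\rho(I)\ge s$. For $s\ge r$ this is empty. For $s<r$ it is the barycentric subdivision of $K(v,t)$, where $t$ is empty if $s=0$ and $t=\mathsf a(\mathsf{ca})^{s-1}$ otherwise. This is contractible by Lemma 4.2. The colimit is therefore $U_{r-1}$, as required. ∎

## 5. The coherence of connections

We can now show that nothing is lost by forgetting the connections.

**Theorem 5.1.** *The functor $R\colon\mathbf{Cub}\to\mathbf Q$ is fully faithful.*

Fix cubical categories $X$ and $Y$. For $f\colon k\to l$ in $\Delta_+$, put
$$T(f)=\mathrm{Map}_{\mathrm{Psh}(\mathbf P^k)}(f^*X_l,Y_k).$$
Let $\mathbf T$ be the twisted arrow category of $\Delta_+$. Its objects are the morphisms $f$, and it has a morphism $f\to hfg$ for each pair $(g,h)$ for which the composite exists. The structure maps of $X$ and $Y$ make $T$ a functor on $\mathbf T$.

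Presheaves on $\mathbf E$ are the sections of a fibration with fibres $\mathrm{Psh}(\mathbf P^k)$. The usual end formula for maps between sections (see [11, §§5 and 7]) gives
$$\mathrm{Map}(X,Y)\simeq\lim_{f\in\mathbf T}T(f).\tag{1}$$

**Proposition 5.2.** *The category $\mathbf T$ is opposite to the category of words. The word corresponding to $f$ has rank equal to the size of the image of $f$, and $\mathrm{id}_r$ corresponds to $u_r$.*

*Proof.* To $f\colon k\to l$ assign the word
$$\mathsf c\,\mathsf a^{n_1}\,\mathsf c\,\mathsf a^{n_2}\cdots\mathsf a^{n_l}\,\mathsf c,\qquad n_j=|f^{-1}(j)|.$$
This is a bijection on objects, with the stated effect on ranks and identities. Number the $\mathsf a$'s from $1$ to $k$ and the $\mathsf c$'s from $0$ to $l$. Then the $i$th $\mathsf a$ precedes the $j$th $\mathsf c$ exactly when $f(i)\le j$.

Let $f'\colon k'\to l'$ be another object. Morphisms $h\colon l\to l'$ correspond bijectively to order-preserving maps $h^\vee\colon[l']\to[l]$ which preserve both ends, by the rule
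$$j\le h^\vee(j')\iff h(j)\le j'.$$
A pair consisting of $g\colon k'\to k$ and $h\colon l\to l'$ thus gives a map from the word of $f'$ to the word of $f$, using $g$ on the $\mathsf a$'s and $h^\vee$ on the $\mathsf c$'s. This map preserves the order exactly when, for all $i$ and $j'$,
$$f'(i)\le j'\iff fg(i)\le h^\vee(j').$$
That condition says that $f'=hfg$. ∎

**Proposition 5.3.** *The functor $T$ takes rank-preserving morphisms to equivalences.*

*Proof.* Each word of rank $r$ has a unique morphism to $u_r$, so by the two-out-of-three property we need only consider these morphisms. Write $f=hg$ with $g\colon k\to r$ surjective and $h\colon r\to l$ injective. The map in question is
$$T(\mathrm{id}_r)\to T(g)\to T(hg).$$
The second factor is an equivalence, because $h^*X_l\to X_r$ is one.

For the first factor, it is enough to show that $T(p)\to T(ps)$ is an equivalence when $p\colon m\to r$ is arbitrary and $s\colon m+1\to m$ is the surjection identifying $i$ with $i+1$. Let $d\colon m\to m+1$ be the injection which misses $i$. Since $sd=\mathrm{id}$, the map $T(ps)\to T(psd)=T(p)$ is a retraction. We show that this retraction is an equivalence.

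Put $Z=p^*X_r$. This is an $m$-fold category, because $\mathbf{Cat}$ is cartesian closed. The retraction is the composite
$$\mathrm{Map}(s^*Z,Y_{m+1})\xrightarrow{\ d^*\ }\mathrm{Map}(Z,d^*Y_{m+1})\longrightarrow\mathrm{Map}(Z,Y_m),$$
and the second map is an equivalence by Definition 3.2(ii).

Regard $s^*Z$ and $Y_{m+1}$ as diagrams of double categories, with $P_i$ horizontal and $P_{i+1}$ vertical, indexed by the remaining variables. Then $d^*$ is the functor $V$. Every value of $s^*Z$ has the form $\mathrm{Sq}(C)$ for an $\infty$-category $C$, and every value of $Y_{m+1}$ has companions. By Proposition 2.6(i), $V$ induces an equivalence on the space of maps from any value of the first diagram to any value of the second. Taking the end over the remaining variables shows that $d^*$ induces an equivalence. ∎

*Proof of Theorem 5.1.* Let $e_r\colon r\to r+1$ be the injection which misses the last element. The space $\mathrm{Map}(RX,RY)$ is the limit of the zigzag
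$$T(\mathrm{id}_0)\to T(e_0)\leftarrow T(\mathrm{id}_1)\to T(e_1)\leftarrow\cdots,$$
in which the rightward maps are equivalences. Under (1), the map induced by $R$ is restriction to this zigzag.

Filter both $\mathbf T$ and the zigzag by rank. The limit over the part of the zigzag of rank at most $r$ projects to $T(\mathrm{id}_r)$ by an equivalence. By Theorem 4.3 and Propositions 5.2 and 5.3, so does the limit over the corresponding part of $\mathbf T$. Restriction is therefore an equivalence at every stage, and hence in the limit over $r$. ∎

## 6. The equivalence

It remains to compare square multiple categories with globular ones. We do this by adapting the idea of folding from [2].

**Definition 6.1.** For a $k$-fold category $Z$ with $k\ge1$, put
$$Z^\flat([m],-)=Z([m],-)\times_{Z(1,-)^{m+1}}Z(1,\dots,1)^{m+1},$$
where the last factor is a constant presheaf. Define $\Gamma_k\colon\mathbf M_k\to\mathbf W_k$ recursively by $\Gamma_0=\mathrm{id}$ and
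$$(\Gamma_kZ)([m],-)=\Gamma_{k-1}\bigl(Z^\flat([m],-)\bigr).$$

This is the usual underlying $k$-fold Segal space [14]. To see that it lies in $\mathbf W_k$, note that $Z^\flat([m],-)$ is a limit of $(k-1)$-fold categories and that $\Gamma_{k-1}$ preserves limits and constant objects. Thus $\Gamma_kZ$ is a Segal object in $\mathbf W_{k-1}$ whose zeroth term is constant. It is complete because $(\Gamma_kZ)(-,1,\dots,1)=Z(-,1,\dots,1)$.

The $\Gamma_k$ commute with setting the last variable equal to $1$, so they give a functor $\Gamma\colon\mathbf M\to\mathbf W$.

**Lemma 6.2.** *Let $\mathbf B$ be a small category with a terminal object $b_0$. Consider the diagrams $D\colon\mathbf B^{\mathrm{op}}\to\mathbf M_2$ such that $D(b_0)$ is square and every map $VD(b_0)\to VD(b)$ is an equivalence. The functor $D\mapsto HD$ is fully faithful on these diagrams.*

*Proof.* Every vertical arrow of $D(b)$ comes from $D(b_0)$, so $D(b)$ has companions. For two such diagrams, Theorem 2.5 gives
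$$\mathrm{Map}(D,D')\simeq\mathrm{Map}(VD,VD')\times_{\mathrm{Map}(VD,HD')}\mathrm{Map}(HD,HD').$$
The diagram $VD$ is constant and $b_0$ is initial in $\mathbf B^{\mathrm{op}}$. So the map from the first factor to the base is
$$\mathrm{Map}\bigl(VD(b_0),VD'(b_0)\bigr)\to\mathrm{Map}\bigl(VD(b_0),HD'(b_0)\bigr).$$
This is an equivalence, since $\kappa$ identifies $VD'(b_0)$ with the underlying $\infty$-category of $HD'(b_0)$. ∎

**Proposition 6.3.** *The restriction of $\Gamma_k$ to $\mathbf Q_k$ is fully faithful, and so is the restriction of $\Gamma$ to $\mathbf Q$.*

*Proof.* The second assertion follows from the first by taking limits. We prove the first by induction on $k$, the cases $k\le1$ being trivial.

Let $Z$ be in $\mathbf Q_k$. Put $Z^{(1)}=Z$, and for $2\le j\le k$ obtain $Z^{(j)}$ from $Z^{(j-1)}$ by applying $H$ with $P_1$ horizontal and $P_j$ vertical. These are $k$-fold categories, because $H$ preserves limits and takes values in $\mathbf W_2$. Explicitly,
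$$Z^{(j)}([m],P_2,\dots,P_k)=Z([m],P_2,\dots,P_k)\times_{Z(1,P_2,\dots,P_k)^{m+1}}Z(1,\dots,1,P_{j+1},\dots,P_k)^{m+1}.$$
In particular $Z^{(k)}=Z^\flat$.

Fix $j$ and $P_{j+1},\dots,P_k$. For $b\in\mathbf P^{j-2}$ consider the double category
$$D(b)=Z^{(j-1)}(-,b,-,P_{j+1},\dots,P_k).$$
The formula shows that $VD(b)$ is independent of $b$, and that
$$D(1,\dots,1)=Z(-,1,\dots,1,-,P_{j+1},\dots,P_k).$$
Since $Z$ is square, the equivalences $\kappa$ let us exchange a variable with an adjacent entry $1$, naturally in the other variables. Hence $D(1,\dots,1)$ is equivalent to $Z(-,-,1,\dots,1,P_{j+1},\dots,P_k)$, which is square.

Lemma 6.2 therefore applies to $D$. Now let $P_{j+1},\dots,P_k$ vary. A fully faithful functor induces a fully faithful functor on diagrams, so the passage from $Z^{(j-1)}$ to $Z^{(j)}$ induces equivalences on mapping spaces. It follows that $Z\mapsto Z^\flat$ is fully faithful on $\mathbf Q_k$.

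Finally, each $Z^\flat([m],-)$ is a limit of objects of $\mathbf Q_{k-1}$, so it belongs to $\mathbf Q_{k-1}$. By the inductive hypothesis, the passage from $Z^\flat$ to $\Gamma_kZ$ is also fully faithful. ∎

**Theorem 6.4.** *The functors*
$$\mathbf W\xrightarrow{\ N\ }\mathbf{Cub}\xrightarrow{\ R\ }\mathbf Q\xrightarrow{\ \Gamma\ }\mathbf W$$
*are equivalences, and their composite is equivalent to the identity. Each functor $\Gamma_k\colon\mathbf Q_k\to\mathbf W_k$ is also an equivalence.*

*Proof.* Put $\Phi=\Gamma RN$. We first identify the cells of $\Phi C$.

Let $C^\simeq$ be the space of objects of $C$. Let $C^{[1]}$ represent $A\mapsto\mathrm{Map}(A\otimes[1],C)$, and put
$$C'=C^{[1]}\times_{C\times C}(C^\simeq\times C^\simeq).$$
If $A$ has a contractible classifying space, then $\mathrm{Map}(A,C^\simeq)\simeq C^\simeq$, and so
$$\mathrm{Map}(A,C')\simeq\mathrm{Map}(SA,C).$$
This applies to globes, and by Theorem 2.2(ii) it applies to $A=P_k\otimes\dots\otimes P_2$. The latter case gives
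$$(NC)_k^\flat([1],-)\simeq(NC')_{k-1}.$$
Thus the $k$-cells of $\Phi C$ are the $(k-1)$-cells of $\Phi C'$. The objects of $\Phi C$ are those of $C$. Induction on $k$ and Proposition 2.4 now give natural equivalences
$$\mathrm{Map}(D_k,\Phi C)\simeq\mathrm{Map}(D_{k-1},C')\simeq\mathrm{Map}(SD_{k-1},C)\simeq\mathrm{Map}(D_k,C),$$
compatible with sources and targets.

The values of $\Phi C$ are finite limits of corepresentable functors of $C$. So $\Phi$ is accessible and preserves limits, and it has a left adjoint $L$. We have just shown that $L$ fixes the globes and their source and target inclusions. Since it preserves colimits, it fixes the objects of $\Theta$ and the inert morphisms between them, meaning those induced by maps of the generating globular sets. No further coherence is needed here, because the mapping spaces are discrete.

We claim that $L$ fixes every morphism $x\colon D_k\to\theta$ in $\Theta$, and we argue by induction on $k$. For $k=0$ the morphism is inert. For $k>0$ it factors through an inert morphism $\theta'\to\theta$ with $\dim\theta'\le k$ (see [5]), so we may assume that $\dim\theta\le k$. Then $\theta=\nu K$ for an acyclic complex $K$ with $K_{k+1}=0$; see [23]. The boundary homomorphism is injective on $K_k$, so a $k$-cell of $\theta$ is determined by its $(k-1)$-dimensional source and target. By the inductive hypothesis, $Lx$ and $x$ have the same source and target. Hence $Lx=x$.

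A morphism in $\Theta$ is determined by its restrictions to globes, so $L$ is the identity on $\Theta$. By density $L\simeq\mathrm{id}$, and therefore $\Phi\simeq\mathrm{id}$.

The fully faithful functor $\Gamma\colon\mathbf Q\to\mathbf W$ is thus essentially surjective, so it is an equivalence. The same holds for each $\Gamma_k$, because $\mathbf W\to\mathbf W_k$ is essentially surjective. It follows that $RN$ is an equivalence. Since $R$ is fully faithful by Theorem 5.1, both $R$ and $N$ are equivalences. ∎

We have arrived at the universal property.

**Theorem 6.5.** *The inclusion $\mathbf{Cat}\to\mathbf W$ is the universal directed interval. That is, for every presentably monoidal $\infty$-category $\mathcal C$, restriction gives an equivalence between*

(i) *colimit-preserving monoidal functors $(\mathbf W,\otimes)\to\mathcal C$, and*

(ii) *colimit-preserving lax monoidal functors $(\mathbf{Cat},\times)\to\mathcal C$ which preserve the unit.*

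*Proof.* The monoidal functor $F\colon\mathbf{Cub}\to\mathbf W^{\mathrm{rev}}$ of Example 3.4 is an equivalence, because its right adjoint $N$ is one. It takes the universal directed interval of Proposition 3.3 to the inclusion of $\mathbf{Cat}$. This proves the theorem for $\mathbf W^{\mathrm{rev}}$, and reversing all tensor products proves it for $\mathbf W$. ∎

## 7. Relations with earlier work

We now set the results beside those already known.

The equivalence $\mathbf W\simeq\mathbf{Cub}$ is the weak counterpart of the theorem of Al-Agl, Brown and Steiner [2], from which we took the ideas of connections and folding. Our multiple categories are complete in every direction. The set-valued case of Theorem 6.4 therefore concerns only strict $\omega$-categories whose invertible cells are identities, and it does not contain the whole of their theorem. We have not treated the variant without completeness.

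Campion [7] characterises the tensor product on $\mathbf W$ using the full subcategory of cubes, and Gepner and Heine [12] present $\mathbf W$ by sheaves on families of oriented polytopes. These descriptions start from higher-dimensional shapes and their strict morphisms, which Steiner's theory computes as chain maps. Marked cubical sets with filling conditions [9] give a different kind of cubical model, in which markings in all dimensions are part of the structure. In Theorem 6.5 the only input is $(\mathbf{Cat},\times)$. In particular, by [22, Theorem 5.11], it recovers the morphisms of augmented directed complexes between cubes as the morphisms between tensor powers of the universal interval.

The equivalence $\mathbf W_2\simeq\mathbf Q_2$ belongs to the conjectures of Gaitsgory and Rozenblyum [10] on the squares functor, settled in [1], [18] and [19]. Loubaton's theorem in [18] also covers categories internal to $(\infty,n)$-categories, and the equivalences $\mathbf W_k\simeq\mathbf Q_k$ are close to what one gets by iterating it. These equivalences alone do not give a monoidal universal property. For that one must identify $\mathbf Q$ with the free monoidal object $\mathbf{Cub}$, and Theorem 5.1 is the step which does this.

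The complexes $K(v,t)$ are subword complexes for the infinite dihedral group, and Lemma 4.2 is a special case of a theorem of Knutson and Miller [17]. They also occur in [22, Example 3.8]. The term $\langle(0,\dots,n)\rangle^\alpha_m$ is there expressed as the sum of the faces obtained by deleting vertices of alternating parities. These faces are precisely the maximal simplexes of $K(v,t)$, where $v$ and $t$ are alternating of lengths $n+1$ and $n-m$, and the first letter of $t$ is determined by $\alpha$.

## 8. The structure of the category of weak $\omega$-categories

We finish with three consequences. The first recognises the tensor product without assuming any identification of its associativity constraints with the strict ones.

**Theorem 8.1.** *Let $\boxtimes$ be a presentably monoidal structure on $\mathbf W$ with unit $1$. Suppose that the reflection onto $(\mathbf{Cat},\times)$ is monoidal, and that Proposition 2.4 holds for $\boxtimes$. Then the identity functor underlies a monoidal equivalence $(\mathbf W,\otimes)\simeq(\mathbf W,\boxtimes)$.*

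*Proof.* Example 3.4 and the proof of Theorem 6.4 use only these properties of the tensor product. We therefore get a monoidal equivalence $F'\colon\mathbf{Cub}\to(\mathbf W,\boxtimes)^{\mathrm{rev}}$. Both $F$ and $F'$ have underlying functor $\Gamma R$, so $F'F^{-1}$ is the required equivalence. ∎

The second shows that an action of weak $\omega$-categories can be specified by cylinders.

**Theorem 8.2.** *Let $\mathcal M$ be a presentable $\infty$-category. An action of $(\mathbf W,\otimes)$ on $\mathcal M$ which preserves colimits in each variable is equivalent to the following data: a functor $\mathbf{Cat}\times\mathcal M\to\mathcal M$, written $(P,M)\mapsto P\cdot M$ and preserving colimits in each variable, together with the structure of a lax action*
$$P\cdot(Q\cdot M)\to(P\times Q)\cdot M,\qquad M\to1\cdot M,$$
*in which the second map is an equivalence.*

*Proof.* Apply Theorem 6.5 to the $\infty$-category of colimit-preserving endofunctors of $\mathcal M$. ∎

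The third is a way to construct weak $\omega$-categories together with a formula for their lax cubes.

**Example 8.3.** Let $\mathcal X$ be a small $\infty$-category with pullbacks. For $P\in\mathbf P$, let $\mathrm{Tw}\,P$ be the poset of pairs $a\le d$, with an arrow $(a,d)\to(b,c)$ when $a\le b\le c\le d$. Call a functor $\mathrm{Tw}\,P\to\mathcal X$ *cartesian* if, for every such chain, it sends the square with vertices $(a,d)$, $(a,c)$, $(b,d)$, $(b,c)$ to a pullback. Let $X(P_1,\dots,P_k)$ be the space of functors
$$\mathrm{Tw}\,P_1\times\dots\times\mathrm{Tw}\,P_k\to\mathcal X$$
which are cartesian in each variable.

A cartesian functor on $\mathrm{Tw}(P\times Q)=\mathrm{Tw}\,P\times\mathrm{Tw}\,Q$ is cartesian in each variable, as one sees from the chains $(a,q)\le(b,q)\le(c,q')\le(d,q')$ and their analogues for $Q$. So $X$ is a presheaf on $\mathbf E$, and it plainly satisfies Definition 3.2(ii). In any one variable it is represented by an $\infty$-category of spans [15], formed in the $\infty$-category of functors cartesian in the other variables. Hence $X$ is a cubical category.

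Theorem 6.4 gives a weak $\omega$-category $\mathrm{Span}_\omega(\mathcal X)$ with
$$\mathrm{Map}\bigl(P_k\otimes\dots\otimes P_1,\mathrm{Span}_\omega(\mathcal X)\bigr)\simeq X(P_1,\dots,P_k).$$
Its underlying $(\infty,k)$-category is $\Gamma_kX_k$, which is Haugseng's $(\infty,k)$-category of iterated spans [14]. For another construction of a weak $\omega$-category of spans, see [13].
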